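\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\RR}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\Lie}{\mathsf L}
\newcommand{\on}{\mathring\nabla}
\newcommand{\hh}{\mathrm{hh}}
\newcommand{\hv}{\mathrm{hv}}
\newcommand{\vv}{\mathrm{vv}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}

\title[Small extra dimensions]{The vacuum Einstein equations with small Ricci-flat extra dimensions}
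\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the vacuum Einstein equations on $M\times K$, where $K$ is a compact Ricci-flat manifold of size $\ve$, for instance a Calabi--Yau manifold. We prove that the Einstein--wave map system whose target is the moduli space of $K$ is their limit as $\ve\to0$. Every smooth globally hyperbolic solution of that system with a noncompact Cauchy surface is, on each compact region, within $O(\ve^2)$ of an exact vacuum spacetime. No smallness, symmetry or analyticity is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the vacuum Einstein equations
\begin{equation}\label{vac}
\Ric(\bG)=0\quad\text{on } M\times K .
\end{equation}
Here $M$ has dimension $d\ge3$, $K$ is a closed connected manifold, and $\bG$ is a Lorentzian metric in which the copies of $K$ are spacelike and have size $\ve$. Kaluza--Klein theory predicts that for small $\ve$ each copy of $K$ is almost Ricci-flat. Its shape then defines a map $u$ from $M$ to the moduli space $(\cU,\fm)$ of Ricci-flat metrics, and $u$ and a metric $\hat g$ on $M$ should solve
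\begin{equation}\label{EWM}
\Ric(\hat g)=u^*\fm,\qquad \tau(u)=0,
\end{equation}
where $\tau$ is the wave map operator. When $K$ is a flat torus, solutions of \eqref{EWM} lift to solutions of \eqref{vac} by an explicit formula. For curved $K$ the formula fails, and the problem is whether \eqref{EWM} describes actual solutions of \eqref{vac}. We show that it does.

\medskip
\noindent\textbf{Theorem (informal version of theorem \ref{main}).}
{\it Let $K$ be a stable, integrable Ricci-flat manifold with $b_1(K)=0$. On compact regions of a spacetime with a noncompact Cauchy surface:

1) every solution of \eqref{EWM} is the limit, as $\ve\to0$, of solutions of \eqref{vac};

2) these solutions are stable under perturbations of their Cauchy data that are polynomially small in $\ve$.}
\medskip

The precise statement needs some definitions. Let $\cU\subset\RR^q$ be open, and let $\ga_u$, $u\in\cU$, be a smooth family of Riemannian metrics on $K$. Write $\Delta_L$ for the Lichnerowicz Laplacian of $\ga_u$ on symmetric 2-tensors, and $\Pi$ for the $L^2$ projection onto its kernel. We assume the following for every $u$.
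\begin{itemize}
\item[(H1)] $\Ric(\ga_u)=0$ and $H^1(K;\RR)=0$.
\item[(H2)] $\Delta_L\ge0$.
\item[(H3)] The map $v\mapsto\varkappa(v)=\Pi\,\partial_v\ga_u$ is a bijection $\RR^q\to\ker\Delta_L$.
\end{itemize}
Such a family passes through every simply connected closed manifold with a parallel spinor, by \cite{DWW} for (H2) and \cite{AKWW} for (H3). This covers K3 surfaces and the simply connected Calabi--Yau, hyperk\"ahler, $G_2$ and $\mathrm{Spin}(7)$ manifolds. With $V(u)$ the volume of $\ga_u$, the target metric is
\begin{equation}\label{target}
\fm(v,v)=\frac1{4V}\int_K|\varkappa(v)|^2+\frac{(\partial_v\log V)^2}{d-2}.
\end{equation}

By lemma \ref{fibre} there is a unique vector field $X(v)$ on $K$ with $\partial_v\ga_u=\varkappa(v)+\Lie_{X(v)}\ga_u$, where $\Lie$ is the Lie derivative. Given $(\hat g,u)$, put $g=V(u)^{-2/(d-2)}\hat g$ and $A_\mu=X(\partial_\mu u)$. We call $A$ the \emph{canonical connection}. The model metric is
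\begin{equation}\label{model}
G^0_\ve=g_{\mu\nu}dx^\mu dx^\nu+\ve^2(\ga_{u(x)})_{ab}(dy^a+A^a_\mu dx^\mu)(dy^b+A^b_\nu dx^\nu).
\end{equation}
The \emph{scaled components} of a tensor are its components in the frame
\begin{equation}\label{frame}
D_\mu=\partial_\mu-A_\mu^a\partial_a,\qquad \ve^{-1}\partial_a .
\end{equation}
Those of $G^0_\ve$ do not depend on $\ve$.

\begin{theorem}\label{main}
Assume \textup{(H1)--(H3)}. Let $(\hat g,u)$ be a smooth solution of \eqref{EWM} such that $(M,\hat g)$ is connected and globally hyperbolic, with a noncompact spacelike Cauchy surface $\Si$. Let $O\Subset M$ be open. Let $\Si'\Subset\Si$ be an open set containing every point of $\Si$ that is causally related to $\overline O$.

1) For all small $\ve$ there are smooth vacuum Cauchy data on $\Si'\times K$ whose development contains $O\times K$, with metric $\bG_\ve$. For every $k$, in scaled components,
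\[
\|\bG_\ve-G^0_\ve\|_{C^k(O\times K)}\le C_k\,\ve^2 .
\]
These components have an asymptotic expansion to all orders in $\ve$.

2) For every $k$ there is an $N$ such that the following holds for small $\ve$. Any smooth vacuum data within $\ve^N$ of the above in $C^N(\Si'\times K)$ have a development containing $O\times K$. In a suitable gauge, its metric is within $\ve^k$ of $\bG_\ve$ in $C^k(O\times K)$.
\end{theorem}

\begin{remark}
The region $O$ is arbitrary, so the approximation holds for as long as the limit solution is smooth, and the moduli may travel any finite distance. For example, let $c$ be a unit speed geodesic of $\fm$. Then
\[
\hat g=-dt^2+t^{2/(d-1)}|dx|^2,\qquad u=c\Big(\sqrt{\tfrac{d-2}{d-1}}\,\log t\Big)
\]
solves \eqref{EWM}. So every geodesic segment of the moduli space is traced, up to $O(\ve^2)$, by the fibres of a vacuum spacetime.
\end{remark}

\begin{remark}
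The theorem is about compact regions and prepared data. It makes no claim about infinite times, or about data that put energy of order one into the massive modes. If $\Si$ is closed, it applies to the domain of dependence of the complement of a point. We do not treat whole closed slices.
\end{remark}

The reduction on Calabi--Yau manifolds has been in constant use in physics since \cite{CHSW}. The metric on the moduli space is studied in \cite{CO}, and $A$ is what physicists call a compensator \cite{DT}. Duff, Ferrara, Pope and Stelle \cite{DFPS} explained that the massive modes cannot simply be set to zero and have to be eliminated perturbatively. This is visible in \eqref{Ehh} below: the Ricci tensor of $G^0_\ve$ has size one unless the pointwise products $\langle\varkappa(\partial_\mu u),\varkappa(\partial_\nu u)\rangle$ are constant on $K$. Penrose \cite{Pe} argued that such compactifications are classically unstable on the time scale of the fibre.

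The closest rigorous result is due to Andersson, Blue, Wyatt and Yau \cite{ABWY}. They proved global stability of the product of $K$ with Minkowski space, for small data and at least nine noncompact space dimensions. For $K=S^1$ and three space dimensions, stability is proved in \cite{HSW}. Ammann, Kr\"oncke and M\"uller \cite{AKM} built spacetimes with a lightlike parallel spinor from curves in the moduli space. Lott \cite{Lo} studied collapsing vacuum spacetimes under curvature bounds, which fail here. Theorem \ref{main} allows large solutions without symmetry, in every dimension $d\ge3$ including $d=4$. We know of no earlier derivation of \eqref{EWM} from \eqref{vac} for general solutions and curved fibres.

The guiding idea comes from the work of Disconzi and Ebin on large surface tension \cite{DE}, and is described in section \ref{geom}. Section \ref{formal} is a rigorous version of the elimination in \cite{DFPS}. The multiplier in section \ref{linear} is the connection in Kato's adiabatic theorem \cite{Ka}. Building a formal solution and then correcting it is a common strategy in singular perturbation problems; see \cite{Hi} for a recent use in relativity. For moduli space approximations in gauge theory, see \cite{St}.

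\begin{notation}
Greek indices refer to $M$ and the indices $a,b,c$ to $K$. Superscripts $\hh$, $\hv$, $\vv$ denote the horizontal, mixed and vertical parts of a symmetric tensor. We put $\de=\ve^2$, and $\Delta=\nabla^*\nabla$ on $K$. Constants $C$ and exponents $p$ may change from line to line and may depend on the number of derivatives, but never on $\ve$. The symbol $O(\ve^\infty)$ means $O(\ve^N)$ in $C^k$ on compact sets, for all $N$ and $k$. By \cite{BS} we write $M=\RR\times\Si$, with $\Si=\{t=0\}$ and with $\partial_t$ orthogonal to the slices, all of which are Cauchy surfaces.
\end{notation}

\subsection{Organization of the paper}
Section \ref{aux} collects standard tools. Section \ref{space} computes the curvature of fibred metrics, and section \ref{formal} solves \eqref{vac} to all orders in $\ve$. Section \ref{linear} proves an energy estimate that is uniform in $\ve$. Section \ref{constraints} solves the constraint equations exactly. Sections \ref{existence} and \ref{convergence} complete the proof.

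\subsection{Scaling by length}
Equation \eqref{vac} is invariant under $\bG\mapsto\ve^{-2}\bG$. After this rescaling the fibres have unit size, and their vibrations have periods of order one. Theorem \ref{main} then gives solutions that live for times of order $1/\ve$, while the shape of the fibre changes by an amount of order one.

\subsection{A geometric interpretation of theorem \ref{main}}\label{geom}
Following \cite{E}, Disconzi and Ebin regard a large surface tension as a force that holds a fluid near the group of volume preserving diffeomorphisms. They split the motion into a motion on that group and a small normal displacement. They control the displacement by inverting the stiff operator and integrating by parts in time.

We regard the fibre metric in the same way, as a field on $M$ with values in the space of metrics on $K$. The Einstein--Hilbert action contains the stiff term $\ve^{-2}\int_KR$, whose critical points are the Ricci-flat metrics. Accordingly we write the fibre metric as $\ga_u+\ve^2\ga_1$, a point of the moduli space plus a small displacement.

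There are two new difficulties. The critical points are saddles and are degenerate along diffeomorphisms, so the force is restoring only after a gauge has been fixed. Also, the Cauchy data cannot be chosen freely.

\section{Auxiliary results}\label{aux}

Let $\beta w=\dive w-\frac12d\tr w$ be the Bianchi operator. For a metric $G$ of any signature \cite{Be},
\begin{equation}\label{DRic}
D\Ric(w)=\tfrac12\Delta_Lw+\tfrac12\Lie_{\beta w}G .
\end{equation}

\begin{lemma}\label{fibre}
The following hold on $(K,\ga_u)$, with solutions that depend smoothly on $u$ and on the data.
\begin{itemize}
\item[(i)] $\Delta$ is invertible on 1-forms. If $d^*e=0$, then $d^*dB=e$ is solvable.
\item[(ii)] Elements of $\ker\Delta_L$ are divergence free and have constant trace.
\item[(iii)] $\partial_v\ga_u=\varkappa(v)+\Lie_{X(v)}\ga_u$ for a unique $X(v)$.
\item[(iv)] If $\beta e=0$, then $D\Ric(w)=(1-\Pi)e$ is solvable.
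\end{itemize}
\end{lemma}

\begin{proof}
On a Ricci-flat manifold $\Delta$ is the Hodge Laplacian, so (i) follows from (H1) with $B=\Delta^{-1}e$. Moreover $\tr\Delta_L=\Delta\tr$ and $\dive\Delta_L=\Delta\dive$, which gives (ii).

Since $\beta\Lie_X\ga=-\Delta X$, there is a unique $X$ for which $\beta$ annihilates $\partial_v\ga-\Lie_X\ga$. By \eqref{DRic} this tensor lies in $\ker\Delta_L$. By (ii), $\Lie_X\ga$ is orthogonal to that kernel, and (iii) follows.

For (iv), solve $\frac12\Delta_Lw=(1-\Pi)e$ with $\Pi w=0$. Then $\Delta\beta w=0$, so $\beta w=0$. The dependence on $u$ is smooth because the kernels have constant dimension.
\end{proof}

We use two facts about a connected noncompact Riemannian manifold $\Si$ and a metric vector bundle with connection over it.

The first is Carleman's inequality \cite[Chapter 28]{Ho}. For $\Si_1\Subset\Si$ there are a smooth function $\rho$ and a constant $C$ such that
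\begin{equation}\label{Carleman}
\lambda^{3/2}\|e^{\lambda\rho}Y\|_{L^2}\le C\|e^{\lambda\rho}\nabla^*\nabla Y\|_{L^2}\qquad(\lambda\ge C)
\end{equation}
for all $H^2$ sections $Y$ supported in $\overline{\Si_1}$. One takes $\rho=e^{c\rho_0}$, where $c$ is large and $\rho_0$ has no critical point in $\overline{\Si_1}$.

The second is that any operator $\nabla^*\nabla+(\text{smooth lower order terms})$ is surjective on $C^\infty(\Si)$. This is Malgrange's theorem \cite{Ma}, which applies because the adjoint has the unique continuation property \cite{Ar}.

On an $n$-dimensional slice with metric $\bar g$ and second fundamental form $k$, let $\pi=(k-(\tr k)\bar g)^{\sharp}$. The vacuum constraints are $\Phi=0$, where
\[
\Phi(\bar g,\pi)=\Big(R(\bar g)-|\pi|^2+\tfrac{(\tr\pi)^2}{n-1},\ \dive\pi\Big).
\]
As in \cite{CS}, we vary the data by means of a function $\phi$ and a vector field $X$:
\begin{equation}\label{York}
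TZ=\Big(\tfrac{\phi}{n-1}\,\bar g,\ -\big(\Lie_X\bar g-(\dive X)\bar g\big)^\sharp\Big),\qquad Z=(\phi,X).
\end{equation}
Then
\begin{equation}\label{P}
PZ:=D\Phi(TZ)=\nabla^*\nabla Z+a\nabla Z+bZ ,
\end{equation}
where $a$ is linear in $\pi$, and $b$ is built from $\Ric(\bar g)$ and $\pi\otimes\pi$.

System \eqref{EWM} is the Euler--Lagrange system of $\cS=\int(R(\hat g)-|du|^2_\fm)\,dv_{\hat g}$. We regard the first variation $\cS'$ as a linear functional with smooth density on compactly supported variations. Such a functional is called \emph{conserved} if it vanishes on $(\Lie_Y\hat g,Yu)$ for every compactly supported vector field $Y$.

\begin{lemma}\label{linEWM}
At the solution in theorem \ref{main}, the equation $D\cS'(w,v)=\sigma$ has a smooth solution on $M$ for every conserved $\sigma$.
\end{lemma}

\begin{proof}
The equation can be written as
\[
D(\Ric-u^*\fm)(w,v)=s,\qquad D\tau(w,v)=s',
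\]
and conservation says that $\beta s+\fm(s',du)=0$. By the Bianchi identity, the left sides satisfy the same relation.

Take zero Cauchy data for $v$, and vary the geometric data by \eqref{York}. The linearized constraints become an inhomogeneous system of the form \eqref{P} on $\Si$, which is solvable by Malgrange's theorem. Choose the remaining components of the Cauchy data of $w$ so that $W=\beta w$ vanishes on $\Si$.

Now replace $D\Ric$ by $\frac12\Delta_L$. The resulting system is normally hyperbolic, so it has a global smooth solution \cite{BGP}. By \eqref{DRic}, this solution satisfies the original equations up to the error $\frac12\Lie_W\hat g$ in the first of them. The relation above gives $\beta\Lie_W\hat g=0$, a homogeneous wave equation for $W$. The constraints give $\nabla W=0$ on $\Si$. Hence $W=0$.
\end{proof}

\section{The space of fibred metrics}\label{space}

Let $U=(g,u,A,g_1,\ga_1)$. Here the Lorentzian metric $g$ and the map $u$ depend only on $x$. The connection $A$, the horizontal tensor $g_1$ and the vertical tensor $\ga_1$ are arbitrary and depend on $(x,y)$. Put $g^\de=g+\de g_1$ and $\ga^\de=\ga_u+\de\ga_1$, and define
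\begin{equation}\label{ansatz}
G_\de(U)=g^\de_{\mu\nu}dx^\mu dx^\nu+\de\,\ga^\de_{ab}(dy^a+A^a_\mu dx^\mu)(dy^b+A^b_\nu dx^\nu).
\end{equation}
From now on $D_\mu$ and scaled components refer to this $A$. Let
\[
[D_\mu,D_\nu]=F^a_{\mu\nu}\partial_a,\qquad S_\mu=\tfrac12(\partial_\mu\ga^\de-\Lie_{A_\mu}\ga^\de),\qquad H_\mu=\tr S_\mu .
\]
Koszul's formula gives
\begin{equation}\label{LC}
\begin{aligned}
\nabla_{D_\mu}D_\nu&=\big(\Gamma^\lambda_{\mu\nu}(g)+O(\de)\big)D_\lambda+\tfrac12\big(F^a_{\mu\nu}-(\ga^\de)^{ab}\partial_bg_{1\mu\nu}\big)\partial_a,\\
\nabla_{\partial_a}D_\mu&=S_{\mu a}{}^b\partial_b+\tfrac\de2(g^\de)^{\nu\lambda}\big(\partial_ag_{1\mu\lambda}-\ga^\de_{ab}F^b_{\mu\lambda}\big)D_\nu,\\
\nabla_{\partial_a}\partial_b&=\Gamma^c_{ab}(\ga^\de)\partial_c-\de S^\mu_{ab}D_\mu .
\end{aligned}
\end{equation}
All these coefficients are smooth in $\de$ up to $\de=0$. The same is therefore true of the Ricci tensor in the frame $D_\mu,\partial_a$. Its vertical part is $\Ric(\ga^\de)+O(\de)=O(\de)$. Hence
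\[
E_\de(U)=\big(\Ric(D_\mu,D_\nu),\ \Ric(D_\mu,\partial_a),\ \de^{-1}\Ric(\partial_a,\partial_b)\big)
\]
is smooth up to $\de=0$. At $\de=0$, \eqref{LC} yields the Gauss--Codazzi formulas
\begin{align}
E_0^\hv&=\nabla^bS_{\mu ab}-\partial_aH_\mu,\label{Ehv}\\
E_0^\hh&=\Ric(g)_{\mu\nu}-D_{(\mu}H_{\nu)}-\langle S_\mu,S_\nu\rangle+\tfrac12\Delta g_{1\mu\nu},\label{Ehh}\\
E_0^\vv&=D\Ric(\ga_1)_{ab}-\tfrac12\nabla_a\nabla_b\tr g_1-\ga_{ac}D^\mu S_{\mu b}{}^c-H^\mu S_{\mu ab}.\label{Evv}
\end{align}
Here $D_\mu$ acts on vertical indices as a Lie derivative, and on Greek indices through the connection of $g$. For the canonical connection, $S_\mu=\frac12\varkappa(\partial_\mu u)$ and $H_\mu=\partial_\mu\log V$. In that case $E_0^\hv=0$, by lemma \ref{fibre}(ii).

Suppose a symmetric tensor $w$ has components $(\alpha^\hh,\de\alpha^\hv,\de\alpha^\vv)$ in the frame $D_\mu,\partial_a$. Then
\begin{equation}\label{pair}
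\langle\Ric-\tfrac12RG,w\rangle=\langle E^\hh-\tfrac12Rg^\de,\alpha^\hh\rangle+2\langle E^\hv,\alpha^\hv\rangle+\langle E^\vv-\tfrac12R\ga^\de,\alpha^\vv\rangle,
\end{equation}
where $R=\tr E^\hh+\tr E^\vv$, and all contractions on the right use $g^\de$ and $\ga^\de$.

Call a triple $e=(e^\hh,e^\hv,e^\vv)$ \emph{reduced} if $e^\hh$ is constant on the fibres, $e^\hv=0$, and $e^\vv\in\ker\Delta_L$. For such $e$, the function $r=\tr e^\hh+\tr e^\vv$ depends only on $x$. Define a functional on variations of $(g,u)$ by
\[
\sigma(e)(\dot g,\dot u)=\int_M\int_K\Big(\langle e^\hh-\tfrac12rg,\dot g\rangle+\langle e^\vv-\tfrac12r\ga_u,\varkappa(\dot u)\rangle\Big).
\]
Trace reversal is invertible in dimension greater than two, and $\ga_u\in\ker\Delta_L$. So by (H3), $e\mapsto\sigma(e)$ is injective.

\begin{lemma}\label{Bianchi}
Let $U(\de)$ be a smooth family with $E_\de(U(\de))=\de^Ne+O(\de^{N+1})$, where $N\ge0$. With all operators evaluated at $U(0)$:
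\begin{itemize}
\item[(i)] $\nabla^ae^\hv_{\mu a}=0$;
\item[(ii)] if $e^\hv=0$ and $e^\hh$ is constant on the fibres, then $\beta e^\vv=0$;
\item[(iii)] if $e$ is reduced and $A(0)$ is canonical, then $\sigma(e)$ is conserved.
\end{itemize}
\end{lemma}

\begin{proof}
For compactly supported $Y$, the integral of \eqref{pair} with $w=\Lie_YG$ vanishes. We take the coefficient of $\de^N$ for three choices of $Y$. By \eqref{LC}, the triple $\alpha$ is as follows, up to $O(\de)$, with $*$ denoting a bounded term:
\[
\begin{array}{ll}
Y=\de\,\phi^\mu(x,y)D_\mu: & \alpha=(0,\ \partial_a\phi_\mu,\ 0),\\[2pt]
Y=\xi^a(x,y)\partial_a: & \alpha=(0,\ *,\ \Lie_\xi\ga_u),\\[2pt]
Y=Y^\mu(x)D_\mu: & \alpha=(\Lie_Yg,\ *,\ 2Y^\mu S_\mu).
\end{array}
\]
These give (i), (ii) and (iii), in that order.
\end{proof}

\section{A new system of equations}\label{formal}

We first eliminate the displacement at leading order. The change of variables $g=V(u)^{-2/(d-2)}\hat g$ is pointwise and commutes with diffeomorphisms. We may therefore regard $\cS$ as a functional of $(g,u)$, and lemma \ref{linEWM} remains valid in these variables.

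\begin{lemma}\label{lift}
Every pair $(g,u)$ has an extension $\Lambda(g,u)=(g,u,A,g_1,\ga_1)$, with $A$ canonical, such that $E_0(\Lambda(g,u))$ is reduced. The map $\Lambda$ is smooth and local in $x$, and
\begin{equation}\label{variation}
\cS'(g,u)=-\sigma\big(E_0(\Lambda(g,u))\big).
\end{equation}
\end{lemma}

\begin{proof}
The canonical connection gives $E_0^\hv=0$. By \eqref{Ehh}, a unique $g_1$ with zero fibre mean makes $E_0^\hh$ constant on the fibres. Lemma \ref{Bianchi}(ii), applied to a constant family, gives $\beta E_0^\vv=0$. Lemma \ref{fibre}(iv) then provides $\ga_1$ such that $E^\vv_0\in\ker\Delta_L$.

Consider the action $\ve^{-\dim K}\int R\,dv$ of the metric $G_\de(\Lambda(g,u))$. At $\de=0$, the terms of $R$ containing $g_1$ or $\ga_1$ are divergences on $K$. By \eqref{Ehh} and \eqref{Evv}, the remaining terms are $R(g)-2\nabla^\mu H_\mu-|S|^2-|H|^2$. Up to a divergence on $M$, the action is thus
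\[
\int_M\Big(V R(g)+V|d\log V|^2-\tfrac14\int_Kg^{\mu\nu}\langle\varkappa(\partial_\mu u),\varkappa(\partial_\nu u)\rangle\Big)dv_g .
\]
Up to another divergence,
\[
VR(g)\,dv_g=\Big(R(\hat g)-\tfrac{d-1}{d-2}|d\log V|^2_{\hat g}\Big)dv_{\hat g}.
\]
By \eqref{target}, the action is therefore $\cS$.

Its first variation is minus the integral of \eqref{pair}. At $\de=0$ we have $\alpha=(\dot g,*,\partial_{\dot u}\ga_u)$. The Lie derivative part of $\partial_{\dot u}\ga_u$ is orthogonal to $\ker\Delta_L$, and \eqref{variation} follows.
\end{proof}

From now on $(g,u)$ is the solution in theorem \ref{main}, and $U_0=\Lambda(g,u)$. By \eqref{variation}, $E_0(U_0)=0$.

\begin{proposition}\label{series}
There is a smooth family $U(\de)$ with $U(0)=U_0$ such that $G=G_\de(U(\de))$ satisfies $\Ric(G)=O(\ve^\infty)$.
\end{proposition}

\begin{proof}
Suppose that a polynomial $U(\de)$ with $U(0)=U_0$ satisfies $E_\de(U(\de))=\de^Ne+O(\de^{N+1})$ for some $N\ge1$. Adding $\de^N\dot U$ replaces $e$ by $e+DE_0(U_0)\dot U$. We remove $e$ by four such additions. Lemma \ref{Bianchi} applies afresh after each one.

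\emph{Step 1.} By \eqref{Ehv}, a variation $\dot A$ changes $e^\hv_\mu$ by $\frac12d^*d\dot A_\mu$. By lemmas \ref{Bianchi}(i) and \ref{fibre}(i), we can make $e^\hv=0$.

\emph{Step 2.} A variation $\dot g_1$ leaves $e^\hv$ unchanged and changes $e^\hh$ by $\frac12\Delta\dot g_1$. We choose it so that $e^\hh$ becomes constant on the fibres.

\emph{Step 3.} A variation $\dot\ga_1$ changes only $e^\vv$, by $D\Ric(\dot\ga_1)$. By lemmas \ref{Bianchi}(ii) and \ref{fibre}(iv), we can make $e$ reduced.

\emph{Step 4.} Take $\dot U=D\Lambda(\dot g,\dot u)$. The triple $E_0\circ\Lambda$ is always reduced, and it vanishes at $(g,u)$. So its derivative there is reduced too. By \eqref{variation}, the new error is a reduced triple with functional $\sigma(e)-D\cS'(\dot g,\dot u)$. By lemma \ref{Bianchi}(iii), $\sigma(e)$ is conserved. Lemma \ref{linEWM} gives $(\dot g,\dot u)$ for which the new functional is zero, and so the new error is zero.

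Induction on $N$ gives a formal series whose coefficients are smooth on all of $M\times K$. Borel's lemma gives $U(\de)$. The metric $G$ is defined over any given compact subset of $M$ once $\ve$ is small.
\end{proof}

\section{Analysis of the linearized operator}\label{linear}

Fix $T$ and a compact set $M'\subset\{|t|\le T\}$. All estimates in this section are over $M'$.

We may absorb the $\de$-dependence of the first two entries of $U(\de)$ into $g_1$ and $\ga_1$. Thus $G$ has the form \eqref{ansatz} with our fixed $(g,u)$, and with $A,g_1,\ga_1$ smooth in $\de$. Through the frame \eqref{frame}, tensors become sections of bundles formed from $TM\oplus TK$, which do not depend on $\ve$. We call a tensor or an operator \emph{regular} if its scaled components or coefficients are smooth in $(x,y,\ve)$ up to $\ve=0$.

Fix a connection $\on$ on $TM\oplus TK$ that preserves the splitting and does not depend on $\ve$. We require that along each fibre it be trivial on $TM$ and equal to the Levi-Civita connection of $\ga_u$ on $TK$. Write $\on_\mu$ for $\on_{D_\mu}$ and $\on_a$ for $\on_{\partial_a}$. By \eqref{LC},
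\begin{equation}\label{reg}
\nabla_{D_\mu}=\on_\mu+\text{regular},\qquad \nabla_{\ve^{-1}\partial_a}=\ve^{-1}\on_a+\text{regular}.
\end{equation}
It follows that $\Riem(G)=\ve^{-2}\Riem(\ga_u)+\ve^{-1}(\text{regular})$. It also follows that $\nabla\nu$ is regular, where $\nu$ is the unit normal to the slices $t=\text{const}$.

Let $\Box_L$ be the Lichnerowicz operator of $G$. By \eqref{reg},
\begin{equation}\label{structure}
\Box_L=-(g^\de)^{\mu\nu}\on_\mu\on_\nu+\ve^{-2}\cL-\on_a\big(c^{ab}\on_b\,\cdot\,\big)+\ve^{-1}\mathcal B+\mathcal C .
\end{equation}
The terms are as follows.
\begin{itemize}
\item $\cL$ acts on each fibre, as $\Delta$ on the $\hh$ and $\hv$ parts and as $\Delta_L$ on the $\vv$ part.
\item $c^{ab}=\de^{-1}\big((\ga^\de)^{ab}-\ga_u^{ab}\big)$ is regular and symmetric.
\item $\mathcal B$ is a first order operator along the fibres, independent of $\ve$.
\item $\mathcal C$ is a regular first order operator in $\on_\mu$ and $\on_a$.
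\end{itemize}
In the unscaled frame $D_\mu,\partial_a$, the coefficients of $\de\,\Box_L$ are smooth in $\de=\ve^2$. Each vertical index contributes one factor of $\ve$ on passing to scaled components. Hence the odd power $\ve^{-1}$ can only connect components whose numbers of vertical indices have opposite parity. In particular, $\mathcal B$ maps the $\hh$ and $\vv$ parts into the $\hv$ part.

We measure scaled components with the positive metric $g^+\oplus\ga_u$, where $g^+$ is $g$ with the sign of $dt^2$ reversed. Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the corresponding $L^2$ product and norm on a slice. The operator $\cL$ is self-adjoint and, by (H2), nonnegative.

We now let $\Pi$ denote the fibrewise projection onto $\ker\cL$. This kernel consists exactly of the reduced triples. It has constant dimension and no $\hv$ part, so
\begin{equation}\label{parity}
\Pi\mathcal B\Pi=0 .
\end{equation}
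Put $w^\perp=(1-\Pi)w$ and $\|w\|_1^2=\|w\|^2+\sum_a\|\on_aw\|^2$, and define
\[
\mathcal N(w)^2=\|w\|^2+\sum_\mu\|\on_\mu w\|^2+\ve^{-2}\|w^\perp\|_1^2 .
\]
By ellipticity on the fibres, $(\cL w,w)$ is comparable to $\|w^\perp\|_1^2$, and
\begin{equation}\label{vertical}
\|w\|_1\le C\|w\|+C\ve\,\mathcal N(w).
\end{equation}

\begin{proposition}\label{energy}
For small $\ve$, every $w$ that is smooth on a time slab containing $t=0$ and is supported in $M'\times K$ satisfies
\[
\mathcal N(w(t))\le C\,\mathcal N(w(0))+C\Big|\int_0^t\|\Box_Lw\|\,dt'\Big| .
\]
\end{proposition}

\begin{proof}
We use the multiplier
\[
\mathcal Z=\Pi\on_0\Pi+(1-\Pi)\on_0(1-\Pi)=\on_0+\Gamma,\qquad \Gamma=(2\Pi-1)[\on_0,\Pi].
\]
The operators $\Pi$ and $\Gamma$, and their commutators with $\on_\mu$, act on each fibre by smooth kernels. In particular $\|\mathcal Zw\|\le C\mathcal N$, where $\mathcal N=\mathcal N(w)$. We pair each term of \eqref{structure} with $\mathcal Zw$.

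\emph{The horizontal term.} The commutators $[\on_\mu,\on_\nu]$ are regular first order operators along the fibres, so they are controlled by \eqref{vertical}. Integration by parts gives
\[
\big(-(g^\de)^{\mu\nu}\on_\mu\on_\nu w,\mathcal Zw\big)=\frac d{dt}\Big[\mathcal E_0+O(\|w\|\mathcal N)\Big]+O(\mathcal N^2).
\]
Here $\mathcal E_0=\frac12\int\big(-(g^\de)^{00}|\on_0w|^2+(g^\de)^{ij}\langle\on_iw,\on_jw\rangle\big)$, with $i,j$ tangent to $\Si$. It is comparable to $\sum_\mu\|\on_\mu w\|^2$.

\emph{The stiff term.} Since $\cL=(1-\Pi)\cL(1-\Pi)$,
\[
\ve^{-2}(\cL w,\mathcal Zw)=\ve^{-2}(\cL w^\perp,\on_0w^\perp)=\frac d{dt}\,\frac{(\cL w^\perp,w^\perp)}{2\ve^2}+O\big(\ve^{-2}\|w^\perp\|_1^2\big).
\]
The error involves only $w^\perp$ and is $O(\mathcal N^2)$. This is the reason for using $\mathcal Z$ in place of $\on_0$.

\emph{The term with $c$.} It contributes $\frac12\frac d{dt}(c^{ab}\on_aw,\on_bw)+O(\|w\|_1^2)$.

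\emph{The remaining terms.} Both $\ve^{-1}\mathcal Bw^\perp$ and $\mathcal Cw$ are $O(\mathcal N)$ in $L^2$. This leaves $\ve^{-1}\mathcal B\Pi w$, which is too large to estimate directly. By \eqref{parity} it is orthogonal to $\ker\cL$, so we can integrate by parts in time:
\[
\ve^{-1}(\mathcal B\Pi w,\mathcal Zw)=\ve^{-1}(\mathcal B\Pi w,\on_0w^\perp)=\frac d{dt}\big(\mathcal B\Pi w,\ve^{-1}w^\perp\big)+O(\mathcal N^2).
\]
We used that $\mathcal B\Pi$ has a smooth kernel on each fibre. The quantity being differentiated is $O(\|w\|\mathcal N)$.

Let $\mathcal E$ be the sum of all the differentiated quantities, plus a large multiple of $\|w\|^2$. By \eqref{vertical}, $\mathcal E$ is comparable to $\mathcal N^2$ for small $\ve$. We have shown that $|\mathcal E'|\le C\mathcal N^2+C\mathcal N\|\Box_Lw\|$, and Gronwall's inequality finishes the proof.
\end{proof}

\section{Analysis of the constraints}\label{constraints}

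Let $(\bar g,\pi)$ be the data induced by $G$ on $\Si\times K$. By proposition \ref{series}, $\Phi(\bar g,\pi)=O(\ve^\infty)$. We have to remove this error.

The tensor $\pi$ is regular because $\nabla\nu$ is. The metric $\bar g$ has the form \eqref{ansatz} over the base $\Si$, and its connection is canonical at $\de=0$. So \eqref{Ehv}--\eqref{Evv} show that $\Ric(\bar g)$ is regular. Hence the coefficients $a,b$ in \eqref{P} are regular.

In this section $\nabla$ and all norms are those of $\bar g$, with the volume form divided by $\ve^{\dim K}$. Put
\[
B(Z,Y)=(\nabla Z,\nabla Y)+(a\nabla Z+bZ,Y),
\]
and fix smooth open sets $\Si'\Subset\Si_1\Subset\Si_2\Subset\Si$.

\begin{lemma}\label{adjoint}
For small $\ve$ and all $Y\in H^1_0(\Si_1\times K)$,
\[
\|Y\|_{H^1}\le C\sup\big\{B(Z,Y):\ Z\in H^1_0(\Si_2\times K),\ \|Z\|_{H^1}\le1\big\}.
\]
\end{lemma}

\begin{proof}
If not, there are $\ve_j\to0$ and $Y_j$ with $\|Y_j\|_{H^1}=1$ for which the supremum tends to zero. Let $\rho$ be the weight in \eqref{Carleman}, regarded as a function on $\Si\times K$. Its gradient is bounded uniformly in $\ve$. Taking $Z=e^{2\lambda\rho}Y_j$ gives, for each fixed $\lambda\ge1$,
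\begin{equation}\label{Cacc}
\|e^{\lambda\rho}\nabla Y_j\|\le C\lambda\|e^{\lambda\rho}Y_j\|+o(1),
\end{equation}
with $C$ independent of $\lambda$.

By \eqref{reg}, the scaled components of $Y_j$ are bounded in the fixed space $H^1(\Si_2\times K)$, and $\|\on_aY_j\|=O(\ve_j)$. A subsequence converges weakly in that space, and strongly in $L^2$, to a limit $Y$ with $\on_aY=0$. By (H1), $K$ has no nonzero parallel vector field. So $Y$ is a section of $\RR\oplus T\Si$ over $\Si$, supported in $\overline{\Si_1}$. By \eqref{Cacc} with $\lambda=1$, $Y\neq0$.

Now let $Z$ be a smooth section of $\RR\oplus T\Si$ with compact support in $\Si_2$, lifted horizontally. Then $\on_aZ=0$, so $\nabla Z=\nabla^\Si Z+(\text{regular})Z$. Passing to the limit in $B(Z,Y_j)\to0$, we get
\[
\int_\Si V\langle\nabla^\Si Z,\nabla^\Si Y\rangle+\langle a_0\nabla^\Si Z,Y\rangle+\langle Z,f\rangle=0 .
\]
Here $a_0$ is smooth. The section $f$ is a weak $L^2$ limit of fibre integrals of quantities bounded pointwise by $C(|\nabla Y_j|+|Y_j|)$.

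By \eqref{Cacc} and lower semicontinuity, both $\|e^{\lambda\rho}f\|$ and $\|e^{\lambda\rho}\nabla^\Si Y\|$ are at most $C\lambda\|e^{\lambda\rho}Y\|$. Therefore $Y\in H^2$, and
\[
\|e^{\lambda\rho}(\nabla^\Si)^*\nabla^\Si Y\|\le C\lambda\|e^{\lambda\rho}Y\|\qquad\text{for all }\lambda\ge1 .
\]
For large $\lambda$, \eqref{Carleman} now forces $Y=0$, a contradiction.
\end{proof}

\begin{proposition}\label{data}
For small $\ve$ there are smooth solutions of the vacuum constraints, defined near $\overline{\Si'}\times K$, that differ from $(\bar g,\pi)$ by $O(\ve^\infty)$.
\end{proposition}

\begin{proof}
By lemma \ref{adjoint} and the Riesz theorem, there is a linear map $f\mapsto Z$ such that $PZ=f$ in $\Si_1\times K$ and $\|Z\|_{H^1}\le C\|f\|$.

Choose $\chi_1,\chi_2\in C_c^\infty(\Si_1)$, with $\chi_1=1$ near $\overline{\Si'}$ and $\chi_2=1$ near the support of $\chi_1$. Put $\mathcal Rf=\chi_2Z$. In fixed coordinates, the coefficients of $P$, their derivatives and the inverse of its ellipticity constant are bounded by powers of $\ve^{-1}$. Interior regularity therefore gives
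\[
\|\mathcal Rf\|_{H^{k+2}}\le C\ve^{-p}\|f\|_{H^k}
\]
in fixed Sobolev norms.

Write $\Phi((\bar g,\pi)+TZ)=\Phi(\bar g,\pi)+PZ+Q(Z)$. For large $k$, the remainder $Q$ maps $H^{k+2}$ to $H^k$. On a ball of sufficiently small radius $\varrho\le\ve^{p}$, its Lipschitz constant is at most $C\ve^{-p}\varrho$. Since $\Phi(\bar g,\pi)=O(\ve^\infty)$, the equation
\[
f=-\chi_1\big(\Phi(\bar g,\pi)+Q(\mathcal Rf)\big)
\]
is solved by contraction in the ball of radius $\ve^N$ in $H^k$, for any large $N$ and all small $\ve$. By uniqueness, the fixed points for different $k$ and $N$ agree when $\ve$ is small. Thus $f=O(\ve^\infty)$.

Where $\chi_1=1$, the data $(\bar g,\pi)+T\mathcal Rf$ satisfy $\Phi=0$. In the interior of that set this is a nonlinear elliptic system for $\mathcal Rf$, so the data are smooth there.
\end{proof}

\section{Proof of theorem \ref{main}: existence}\label{existence}

Let $\mathcal K\subset M$ be the union of $\overline O$ and the causal segments joining $\overline O$ to $\Si$. It is compact, and $\mathcal K\cap\Si\subset\Si'$. Choose $\chi\in C_c^\infty(M)$, equal to $1$ near $\mathcal K$, with $\operatorname{supp}\chi\cap\Si\subset\Si'$. Choose $T$ so that $\operatorname{supp}\chi\subset\{|t|<T\}$. Let $M'$ be a compact neighborhood, within the slab $|t|\le T$, of the set of points causally related to $\operatorname{supp}\chi$.

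\subsection{The reduced equation}
For $\bG=G+w$, let $W^C=\bG^{AB}\big(\Gamma(\bG)-\Gamma(G)\big)^C_{AB}$, where capital indices refer to $M\times K$. We solve
\begin{equation}\label{reduced}
\Ric(\bG)-\tfrac12\Lie_W\bG=(1-\chi)\Ric(G).
\end{equation}
This is a quasilinear wave system \cite{CB}. With $\nabla$ the connection of $G$, it has the form
\begin{equation}\label{wave}
\bG^{AB}\nabla_A\nabla_Bw=\Riem(G)*w+\nabla w*\nabla w+2\chi\Ric(G),
\end{equation}
where $*$ denotes contractions with coefficients that are smooth functions of $w$. By \eqref{DRic}, the linearization of the left side of \eqref{reduced} at $w=0$ is $\frac12\Box_L$.

Take smooth vacuum data on $\Si'\times K$ close to $(\bar g,\pi)$, and multiply their difference from $(\bar g,\pi)$ by $\chi$. In the usual way \cite{CB}, choose Cauchy data for $w$ such that $\bG$ induces the cut-off data and $W=0$ on $\Si\times K$. This step is algebraic and costs only a power of $\ve$.

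Fix $k$ larger than the dimension of $M\times K$ plus $4$. Put $\|w\|_{(j)}=\sum_{i\le j}\|\nabla^iw\|$. Up to factors $\ve^{-p}$, this is the $L^2$ norm on a slice of all spacetime derivatives of order at most $j$. Let $\eta$ be the sum of the $H^{k+1}\times H^k$ norm of the Cauchy data and the $C^{k+1}$ norm of $\chi\Ric(G)$.

A smooth solution exists for a short time. It continues as long as
\[
\mathcal M=\sup_t\|w(t)\|_{(k+1)}
\]
stays bounded and $w$ stays pointwise small. We make the bootstrap assumption $\mathcal M\le\ve^{p_0}$, with $p_0$ large enough that $|w|+|\nabla w|\le\ve$.

Under this assumption, the projection $v$ to $M$ of a $\bG$-causal vector satisfies $g(v,v)\le C\ve|v|^2$. So $\bG$-causal curves over $M'$ project to uniformly Lipschitz graphs over $t$, and every limit of such graphs as $\ve\to0$ is $g$-causal. For small $\ve$ this has two consequences:
\begin{itemize}
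\item[(a)] by finite propagation speed, the support of $w$ stays away from the lateral boundary of $M'\times K$;
\item[(b)] every $\bG$-causal curve running from $\overline O\times K$ towards $\Si\times K$ stays in the interior of $\{\chi=1\}$ until it reaches $\Si\times K$.
\end{itemize}

\subsection{Estimates}
We move the nonlinear terms of \eqref{reduced} to the right side. This gives $\|\Box_Lw\|\le C\ve^{-p}(\eta+\mathcal M^2)$. Proposition \ref{energy} and \eqref{reg} then give
\begin{equation}\label{low}
\sup_t\|w\|_{(1)}\le C\ve^{-p}(\eta+\mathcal M^2).
\end{equation}

For higher derivatives we use the standard energy identity for a tensor $\psi$, with multiplier $\nabla_\nu\psi$ and the positive metric $G+2\nu\otimes\nu$. The error terms in that identity are of two kinds. The first involve $\nabla\nu$ and $\nabla w$, which are bounded uniformly in $\ve$, multiplied by $|\nabla\psi|^2$. The second come from commuting derivatives, and are bounded by $|\Riem(G)|\,|\psi|\,|\nabla\psi|$. Gronwall's inequality thus gives, with $C$ independent of $\ve$,
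\begin{equation}\label{standard}
\sup_t\|\nabla\psi\|\le C\|\nabla\psi(0)\|+C\sup_t\big(\|\bG^{AB}\nabla_A\nabla_B\psi\|+\ve^{-2}\|\psi\|\big).
\end{equation}

Take $\psi=\nabla^jw$ with $1\le j\le k$, and apply $\nabla^j$ to \eqref{wave}. Commuting covariant derivatives produces terms $\nabla^i\Riem(G)*\nabla^{j-i}w$. Their coefficients are large, but they contain at most $j$ derivatives of $w$. Every other term is either a derivative of the source, or is at least quadratic in $w$ with at most $j+1$ derivatives on each factor. The equation also bounds $\|w(0)\|_{(k+1)}$ by $C\ve^{-p}\eta$ when $\eta$ is below a fixed power of $\ve$. So \eqref{standard} and the Sobolev product estimates give
\[
\sup_t\|w\|_{(j+1)}\le C\ve^{-p}\Big(\sup_t\|w\|_{(j)}+\eta+\mathcal M^2\Big).
\]
Starting from \eqref{low} and inducting on $j$, we obtain $\mathcal M\le\ve^{-p}(\eta+\mathcal M^2)$ for some $p=p(k)$ and all small $\ve$.

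Suppose that $\eta\le\ve^{N_0}$, with $N_0=N_0(k)$ large. A continuity argument then closes the bootstrap. The solution exists for $|t|\le T$, and
\begin{equation}\label{final}
\sup_{|t|\le T}\|w\|_{(k+1)}\le2\ve^{-p}\eta .
\end{equation}

\subsection{Solution}
In the interior of $\{\chi=1\}$, equation \eqref{reduced} reads $\Ric(\bG)=\frac12\Lie_W\bG$. By the Bianchi identity, $W$ satisfies a homogeneous linear wave equation there. On the initial slice we have $W=0$, and where $\chi=1$ the constraints give $\nabla W=0$. By (b), $W$ vanishes on $O\times K$.

Hence $\Ric(\bG)=0$ on $O\times K$, and this set lies in the development of the given data. Applying this to the data of proposition \ref{data} defines $\bG_\ve$.

\section{Proof of theorem \ref{main}: convergence}\label{convergence}

For the data of proposition \ref{data}, $\eta=O(\ve^N)$ for all $N$ and $k$. Solutions of \eqref{reduced} are unique, so \eqref{final} applies to the same solution for every $k$ once $\ve$ is small enough. Therefore
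\[
\bG_\ve-G=O(\ve^\infty).
\]
By proposition \ref{series} and \eqref{ansatz}, the scaled components of $G$ are smooth in $\ve$. They differ from those of $G^0_\ve$ by $O(\ve^2)$ in the $\hh$ and $\vv$ parts, and by $O(\ve^3)$ in the $\hv$ part. This proves part 1).

For data as in part 2), $\eta\le C\ve^{N-p}$, provided $N$ exceeds the number of derivatives used. Section \ref{existence} gives a development containing $O\times K$. We apply \eqref{final} with enough derivatives, followed by Sobolev's inequality. This shows that the metric is within $C\ve^{N-p}$ of $G$, and hence of $\bG_\ve$, in $C^k$. The exponent $p$ does not depend on $N$, so a large $N$ gives part 2). \qed

\begin{thebibliography}{99}
\bibitem{AKM} Ammann, B.; Kr\"oncke, K.; M\"uller, O. \emph{Construction of initial data sets for Lorentzian manifolds with lightlike parallel spinors}. Comm. Math. Phys. 387 (2021).
\bibitem{AKWW} Ammann, B.; Kr\"oncke, K.; Weiss, H.; Witt, F. \emph{Holonomy rigidity for Ricci-flat metrics}. Math. Z. 291 (2019).
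\bibitem{ABWY} Andersson, L.; Blue, P.; Wyatt, Z.; Yau, S.-T. \emph{Global stability of spacetimes with supersymmetric compactifications}. Anal. PDE 16 (2023).
\bibitem{Ar} Aronszajn, N. \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}. J. Math. Pures Appl. 36 (1957).
\bibitem{BGP} B\"ar, C.; Ginoux, N.; Pf\"affle, F. \emph{Wave equations on Lorentzian manifolds and quantization}. EMS (2007).
\bibitem{BS} Bernal, A. N.; S\'anchez, M. \emph{Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions}. Lett. Math. Phys. 77 (2006).
\bibitem{Be} Besse, A. L. \emph{Einstein manifolds}. Springer (1987).
\bibitem{CO} Candelas, P.; de la Ossa, X. \emph{Moduli space of Calabi--Yau manifolds}. Nucl. Phys. B 355 (1991).
\bibitem{CHSW} Candelas, P.; Horowitz, G.; Strominger, A.; Witten, E. \emph{Vacuum configurations for superstrings}. Nucl. Phys. B 258 (1985).
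\bibitem{CB} Choquet-Bruhat, Y. \emph{General relativity and the Einstein equations}. Oxford (2009).
\bibitem{CS} Corvino, J.; Schoen, R. \emph{On the asymptotics for the vacuum Einstein constraint equations}. J. Differential Geom. 73 (2006).
\bibitem{DWW} Dai, X.; Wang, X.; Wei, G. \emph{On the stability of Riemannian manifold with parallel spinors}. Invent. Math. 161 (2005).
\bibitem{DE} Disconzi, M. M.; Ebin, D. G. \emph{The free boundary Euler equations with large surface tension}. J. Differential Equations 261 (2016).
\bibitem{DT} Douglas, M. R.; Torroba, G. \emph{Kinetic terms in warped compactifications}. J. High Energy Phys. (2009).
\bibitem{DFPS} Duff, M. J.; Ferrara, S.; Pope, C. N.; Stelle, K. S. \emph{Massive Kaluza--Klein modes and effective theories of superstring moduli}. Nucl. Phys. B 333 (1990).
\bibitem{E} Ebin, D. G. \emph{The motion of slightly compressible fluids viewed as a motion with strong constraining force}. Ann. of Math. 105 (1977).
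\bibitem{Hi} Hintz, P. \emph{Gluing small black holes along timelike geodesics I: formal solution}. Preprint (2023).
\bibitem{Ho} H\"ormander, L. \emph{The analysis of linear partial differential operators IV}. Springer (1985).
\bibitem{HSW} Huneau, C.; Stingo, A.; Wyatt, Z. \emph{The global stability of the Kaluza--Klein spacetime}. Preprint (2023).
\bibitem{Ka} Kato, T. \emph{On the adiabatic theorem of quantum mechanics}. J. Phys. Soc. Japan 5 (1950).
\bibitem{Lo} Lott, J. \emph{Collapsing in the Einstein flow}. Ann. Henri Poincar\'e 19 (2018).
\bibitem{Ma} Malgrange, B. \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}. Ann. Inst. Fourier 6 (1956).
\bibitem{Pe} Penrose, R. \emph{On the instability of extra space dimensions}. In: The future of theoretical physics and cosmology, Cambridge (2003).
\bibitem{St} Stuart, D. \emph{The geodesic approximation for the Yang--Mills--Higgs equations}. Comm. Math. Phys. 166 (1994).
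\end{thebibliography}

\end{document}
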